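# A proof of the volume-law phase in weakly monitored interacting spin chains with weak noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of up to 28 spins suggest that weakly monitored spin chains obey a volume law whenever they are interacting, even if the Hamiltonian is integrable. We prove this for all system sizes after adding white noise of arbitrarily small strength $\kappa>0$ to the monitored operators. The proof covers every interacting setup of the monitored XYZ chain without U(1) symmetry. For measurement rates $\gamma\le c\kappa^9$ and any initial state, the Born-averaged second Rényi entropy of a half chain is at least $c\kappa^5\min(L,t)-C$. A maximally mixed state keeps an extensive entropy for exponentially long times. The same bounds hold without added noise when the homodyne phase is close to that of the unitary unraveling.

*Introduction.—* Local measurements remove the entanglement that unitary dynamics creates. The competition produces a transition between volume-law and area-law quantum trajectories [1]. Replica theories describe the volume-law side as an ordered magnet of permutations [2]. Free fermions behave differently: they purify quickly [3], and their field theories give sub-extensive entanglement [4].

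Xing, Turkeshi, Schiró, Fazio and Poletti [5] asked which properties of a Hamiltonian decide between these behaviors. They simulated XYZ chains under homodyne monitoring at one rate, for $L\le28$. Their fits favored a volume law in exactly the interacting setups, regardless of integrability and U(1) symmetry. Later field theories explain how interactions can stabilize a volume law [6]. Chains with both noise and monitoring [7], and families of unravelings of one master equation [8], have also been simulated.

This evidence rests on small sizes or on a replica limit. The closest rigorous works we know concern shallow two-dimensional random circuits [9], where entanglement is bounded by a sum over domain walls. We are not aware of a published proof of a volume-law phase for a monitored spin-1/2 Hamiltonian chain.

Here we give such a proof for the interacting setups of Ref. [5] that have no U(1) symmetry, including the integrable XYZ chain. It uses the Born rule and continuous time, and takes no replica or large-dimension limit. It needs nonzero noise, and so it does not settle the noiseless model of Ref. [5].

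*Model and method.—* Write $X_l,Y_l,Z_l$ for the Pauli matrices. On an open chain of $L$ spins, let

$$H=\sum_l\left(J_xX_lX_{l+1}+J_yY_lY_{l+1}+J_zZ_lZ_{l+1}\right)+h_z\sum_l(-1)^lZ_l .\tag{1}$$

The monitored operators are $O_l=Z_l$ or $O_l=Z_lZ_{l+1}$. For $h_z=0$, relabeling the axes gives the other directions. Throughout, $c,C>0$ denote constants that depend only on the couplings and may change from line to line.

In model I, the Kraus operator of a trajectory obeys

$$dK=\Big[-iH-\tfrac{\kappa+\gamma}{2}\sum_lO_l^2\Big]K\,dt+\sum_lO_lK\,(d\eta_l-i\,d\xi_l).\tag{2}$$

Under a reference measure $\mathbb P$, the processes $\xi_l$ and $\eta_l$ are independent Brownian motions of rates $\kappa$ and $\gamma$. Here $\eta$ is the homodyne record and $\xi$ is a classical field. The state $\rho_t\propto K\rho_0K^\dagger$ is conditioned on both, so pure states stay pure. The physical probability is $\mathrm{tr}(K\rho_0K^\dagger)\,d\mathbb P$. At $\kappa=0$ this is the model of Ref. [5].

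Model II has no added noise, but the detector has a phase $\varphi$:

$$dK=\Big[-iH-\tfrac{\kappa}{2}\sum_lO_l^2\Big]K\,dt-ie^{i\varphi}\sum_lO_lK\,d\xi_l .\tag{3}$$

Every $\varphi$ unravels the master equation of Ref. [5] at rate $\kappa$, and that work takes $\varphi=\pi/2$. In model II we define $\gamma=\kappa|\varphi|$.

We write $\mathbb E$ for the $\mathbb P$-average and an overline for the physical average. Cut the chain into a left part $A$ and a right part $B$, and put $\rho_A=\mathrm{tr}_B\rho_t$. The normalization of the state cancels in

$$\overline{\|\rho_A\|_{\rm HS}}=\mathbb E\,\|\mathrm{tr}_B K\rho_0K^\dagger\|_{\rm HS}.\tag{4}$$

We will bound this quantity using two further facts.

First, let $U$ be the unitary evolution generated by $H+\sum_l\dot\zeta_lO_l$, with $\zeta=\xi+\eta$ in model I and $\zeta=\xi$ in model II. Expanding $K$ and $U$ in iterated Itô integrals shows that $K=\mathcal FU$. In model I, $\mathcal F$ multiplies a term with $n$ integrals over $\eta$ by $i^n$. In model II, it multiplies a term with $n$ integrals by $e^{in\varphi}$. Thus $\mathcal F$ is unitary on $L^2(\mathbb P)$ and factorizes over disjoint space-time regions.

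The mean number of integrals in a region $R$ equals the mean square of the Malliavin derivative there. For a unitary evolution this is the noise rate times the area $|R|$. Since $|i^n-1|^2\le2n$ and $|e^{in\varphi}-1|^2\le2|\varphi|n$,

$$\mathbb E\|(\mathcal F_R-1)U\psi\|^2\le2\gamma|R|\,\|\psi\|^2 ,\tag{5}$$

also when the noise outside $R$ is held fixed.

Second, the $O_l$ commute, so a finite-range rotating frame turns the generator of $U$ into a bounded finite-range one. This remains true if Pauli operators, which we call *kicks*, are applied at fixed times. Lieb–Robinson bounds therefore hold uniformly in the noise path.

We use them in the form of Ref. [10]. Up to an error $Ce^{vt-r}$, a local Heisenberg operator may be evolved within distance $r$ of its support. Moreover, if $U^{\rm cut}$ omits the terms across one bond and $I$ is the $r$-neighborhood of that bond, then

$$\|U-VU^{\rm cut}\|\le Ce^{vt-r},\qquad V=U_I(U_I^{\rm cut})^\dagger .\tag{6}$$

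Here $U_I$ is the evolution restricted to $I$.

*Results.—* Our main result is the following.

**Theorem.** *Suppose that $J_x^2\ne J_y^2$ and that either*

*(i) $O_l=Z_l$ and $J_z\neq0$, or*

*(ii) $O_l=Z_lZ_{l+1}$, and $J_xJ_y\ne0$ or $h_z\neq0$.*

*There are $c,C>0$ such that, in both models, the following hold for $0<\kappa\le1$, $\gamma\le c\kappa^9$, and all $L$ and $t$.*

*(a) For every cut and every initial state,*
$$\overline{\|\rho_A\|_{\rm HS}}\le C\exp\left[-c\kappa^5\min(|A|,|B|,t)\right].$$

*(b) If $\rho_0$ is maximally mixed,*
$$\overline{\|\rho_t\|_{\rm HS}}\le C(1+t)\exp(-c\kappa^5L).$$

The von Neumann entropy satisfies $S\ge S_2=-2\ln\|\rho_A\|_{\rm HS}$. By Jensen's inequality, (a) gives

$$\overline{S(L/2)}\ge\overline{S_2(L/2)}\ge c\kappa^5\min(L,t)-C .$$

By Markov's inequality, a bound of the same form holds for all but an exponentially small fraction of trajectories.

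The parameter choices that the theorem omits are exactly those with $J_x^2=J_y^2$, which conserve a uniform or staggered magnetization, and those that map to free fermions. In the terminology of Ref. [5], with $J_x^2\neq J_y^2$ for the anisotropic chains:

| Hamiltonian | Monitored operator | Status |
|---|---|---|
| XYZ (integrable), XYZz | $\sigma^z$ | volume law proved |
| XY, XYZ, XYZz | $\sigma^z\sigma^z$ | volume law proved |
| XY | $\sigma^x$ | volume law proved |
| XY | $\sigma^z$ or $\sigma^x\sigma^x$ | free fermions |
| XX, XXZ, XXZz | $\sigma^z$ or $\sigma^z\sigma^z$ | U(1), not covered |

The proof has three stages. Lemmas 1–3 show that noisy unitary evolution relaxes two replicas to a finite set of product operators. Lemmas 4 and 5 turn this into a cost for domain walls under the Born rule. A Peierls argument then gives the theorem.

**The role of interactions.** Let $\mathsf G=\{1,X,Y,Z\}$ in case (ii) with $h_z=0$, and let $\mathsf G=\{1,Z\}$ otherwise. Call an operator *symmetric* if it commutes with $\prod_lg_l$ for every $g\in\mathsf G$. Let $\mathfrak g$ be the Lie algebra generated on the infinite chain by the operators $(i\,\mathrm{ad}_H)^kO_l$, $k\ge0$. Related Pauli algebras are classified in Ref. [11].

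**Lemma 1.** *$\mathfrak g$ contains every finitely supported symmetric Pauli string other than the identity.*

*Proof.* If a Pauli string $S$ is in $\mathfrak g$, then $\mathrm{ad}_S^2$ extracts from any element of $\mathfrak g$ the part that anticommutes with $S$. Also, $\mathfrak g$ is stable under commutation with $H$. It is therefore stable under commutation with what remains of $H$ after removing terms that lie in $\mathfrak g$.

For $\mathsf G=\{1,Z\}$, the symmetric strings are the even Jordan–Wigner Majorana monomials. It suffices to obtain all bilinears and one quartic monomial. Indeed, a commutator with a bilinear replaces one factor, and a commutator with a quartic sharing one factor raises the degree by two. All bilinears are generated by the $Z_l$ and $X_lX_{l+1}$.

In case (i), extracting with $Z_{l+1}$ from $[H,Z_l]$ gives $J_xY_lX_{l+1}-J_yX_lY_{l+1}$. Commuting with $Z_l$ and $Z_{l+1}$ exchanges $X$ and $Y$. Since $J_x^2\ne J_y^2$, both strings lie in $\mathfrak g$, and hence so do all bilinears. The remaining part of $H$ is $J_z\sum_l Z_lZ_{l+1}$. Its commutator with $X_lX_{l+1}$ is proportional to $Z_{l-1}Y_lX_{l+1}+X_lY_{l+1}Z_{l+2}$. Extracting with $X_{l-2}X_{l-1}$ gives a quartic monomial.

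In case (ii), applying $\mathrm{ad}_{O_{l-1}}^2\mathrm{ad}_{O_{l+1}}^2$ to $H$ gives
$$p=J_xX_lX_{l+1}+J_yY_lY_{l+1}=X_lX_{l+1}(J_x-J_yO_l)\in\mathfrak g.$$
Then $iO_{l+1}p\in\mathfrak g$. Its commutator with $p$ is proportional to $O_{l+1}(J_x^2+J_y^2-2J_xJ_yO_l)$. If $J_xJ_y\ne0$, we obtain $O_lO_{l+1}$. Commuting $p$ with this and with $O_{l+1}$ gives $J_xY_lY_{l+1}+J_yX_lX_{l+1}$, so both $X_lX_{l+1}$ and $Y_lY_{l+1}$ lie in $\mathfrak g$. If $J_xJ_y=0$, we may take $J_y=0$ and get $X_lX_{l+1}$ directly.

If $h_z\ne0$, commuting $X_lX_{l+1}$ with the field gives $Y_lX_{l+1}-X_lY_{l+1}$. We extract $Y_lX_{l+1}$ with $X_{l-1}X_l$, and commute it with $X_lX_{l+1}$ to get $Z_l$. Since $O_l$ is quartic, this case is complete.

If $h_z=0$, the $XX$ and $YY$ bonds generate all bilinears within each of two disjoint families of Majoranas. The symmetric strings are the monomials that are even in each family, and $O_l$ has bidegree $(2,2)$. A commutator with a $(2,2)$ monomial sharing one factor raises the degree in the other family by two. If the two monomials also share two factors in that other family, it lowers that degree by two. This produces every even bidegree. ∎

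**Two replicas.** Give operators $F$ on two copies of the chain the normalized Hilbert–Schmidt norm $\|F\|$. Superoperators carry the induced norm, and $\|\cdot\|_\infty$ is the operator norm. Define
$$\hat U(F)=U^{\otimes2}FU^{\dagger\otimes2},\qquad \mathcal K_S(F)=[S\otimes1+1\otimes S,F].$$

On one spin, let $v_\alpha$ run over the at most 32 unitaries $g\otimes g'$ and $(g\otimes g')\,\mathrm{SWAP}$, with $g,g'\in\mathsf G$. The products $v_\alpha^{\otimes I}$ are the *vacua* on an interval $I$. Let $\Pi_I$ be the orthogonal projector onto their span, acting as the identity outside $I$.

A symmetric unitary supported in $I$ fixes each vacuum, and a kick changes at most its sign. Both therefore commute with $\Pi_I$. Distinct $v_\alpha$ have overlap at most $1/2$, so $\Pi_I=\sum_\alpha|v_\alpha^{\otimes I}\rangle\langle v_\alpha^{\otimes I}|+O(2^{-|I|})$. Multiplying two such expressions gives

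$$\|\Pi_I\Pi_{I'}-\Pi_{I\cup I'}\|\le C2^{-|I\cap I'|}.\tag{7}$$

Group the spins into segments of a fixed, large, even length $\ell$. Intervals will be unions of segments. Let $q_i=1-\Pi_{I_i}$, where $I_i$ is the union of segments $i$ and $i+1$.

**Lemma 2.** *(a) If $\mathcal K_SF=0$ for all symmetric Pauli strings $S$ on $I$, then $F=\Pi_IF$.*

*(b) Let $P_{\rm e}$ and $P_{\rm o}$ be the products of $1-q_i$ over even and odd $i$ with $I_i\subset I$. Then $(1-P_{\rm e})+(1-P_{\rm o})\ge c(1-\Pi_I)$.*

*Proof.* (a) We may take $F$ supported on $I$ and expand it in Pauli products $P\otimes P'$. Invariance under conjugation by $S\otimes S$ forces $P'\propto Pg^{\otimes I}$ with $g\in\mathsf G$. For each $g$, invariance under $(e^{i\pi S/4})^{\otimes2}$ ties the coefficient of $P$ to that of $PS$ whenever $P$ and $S$ anticommute.

These moves have at most $2|\mathsf G|$ orbits. The strings $g^{\otimes I}$ are fixed. The other strings fall into $|\mathsf G|$ cosets of the symmetric strings, and each coset is one orbit. Indeed, two anticommuting members are joined by one move. For two commuting members $P,P''$, some symmetric $S$ anticommutes with both, and then $PS$ anticommutes with both.

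The solution space thus has dimension at most $2|\mathsf G|^2$. The vacua are that many independent solutions.

(b) By (7), the common kernel of the $q_i$ is the range of $\Pi_I$. For orthogonal projectors, $qq'+q'q\ge-\theta(q+q')$, where $\theta$ is the distance from $(1-q)(1-q')$ to the projector onto their common kernel [12]. For large $\ell$, (7) gives $\theta\le1/4$. Hence $(\sum q_i)^2\ge\frac12\sum q_i$.

The detectability lemma [13] applies to a frustration-free sum of projectors with gap $\Delta$, each commuting with all but two others. It says that $\|P_{\rm e}P_{\rm o}F\|^2\le\|F\|^2/(1+\Delta/4)$ for $F$ orthogonal to the kernel. Now use $\Delta\ge1/2$ and
$$\|F-P_{\rm e}P_{\rm o}F\|\le\|(1-P_{\rm e})F\|+\|(1-P_{\rm o})F\|. \qquad∎$$

By Lemma 1 there are constants $k_0,r_0$ such that the operators $(i\,\mathrm{ad}_H)^kO_l$, with $k\le k_0$ and $l$ within $r_0$ of $I_i$, generate every symmetric string on $I_i$. Lemma 2(a) and finite dimensionality then give

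$$\sum_{k,l}\mathcal K^2_{(i\,\mathrm{ad}_H)^kO_l}\ge c\,q_i .\tag{8}$$

We now fix the scales. Let $m$ be a multiple of $\ell$ of size $C_0\ln(2/\kappa)$, with $C_0$ large, and set

$$b=\lceil C_1m^{4k_0+4}/\kappa\rceil,\qquad w=48mb,\qquad \delta=e^{-m/2}.$$

Increasing $C_0$ makes any fixed polynomial in $w$, multiplied by any fixed positive power of $\delta$, as small as we wish, uniformly in $\kappa$.

**Lemma 3.** *Let $U$ be the evolution for time $b$, and let $|I|\le2w$. Average over the noise within distance $w/8$ of $I$, and fix the other noise arbitrarily. Then*
$$\|(1-\Pi_I)\,\mathbb E\hat U\|\le\delta,\qquad\|\mathbb E\hat U\,(1-\Pi_I)\|\le\delta .$$

That control of a Lie algebra drives the relaxation of moments is known for finite systems [14]. Here we need a bound that is uniform in the surroundings.

*Proof.* First consider the evolution $U_1$ for unit time, and an interval $I$ of length $O(w)$ at distance at least $3m$ from the fixed noise. We claim

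$$\|\mathbb E\hat U_1F\|^2\le\|F\|^2-c\kappa m^{-4k_0-3}\|(1-\Pi_I)F\|^2+Cwe^{-m}\|F\|^2 .\tag{9}$$

Choose a residue $o$ modulo $3m$. For each $i\equiv o$ with $I_i\subset I$, enlarge $I_i$ by $r_0+k_0+2$ spins to a window. Treat the noise outside the windows as a background, and pass to its interaction picture.

Averaging the window noise gives the time-ordered exponential of $-\frac{\kappa'}2\sum_l\mathcal K_{O_l(t)}^2$, where $\kappa'\in[\kappa,2]$ is the rate of $\zeta$. With total error $Cwe^{-m}$, we may compute each $O_l(t)$ within distance $m$ of its window. The exponential then factorizes into contractions $\mathcal G_i$ with disjoint supports, depending on independent background noise. By Jensen's inequality,

$$\|\mathbb E\hat U_1F\|^2\le\Big\langle F,\prod_i\mathbb E[\mathcal G_i^\dagger\mathcal G_i]F\Big\rangle+Cwe^{-m}\|F\|^2 .$$

We compare damped and undamped motion as in Ref. [15]. Along the flow $F_t$ that defines $\mathcal G_i$, the loss of squared norm is $\Lambda=\kappa'\int_0^1\sum_l\|\mathcal K_{O_l(t)}F_t\|^2dt$. A window contains a bounded number of bounded terms, so $\|F_t-F\|^2\le C\Lambda$. Hence $\kappa\int_0^1\sum_l\|\mathcal K_{O_l(t)}F\|^2dt\le C\Lambda$. Averaging over the background and using Jensen's inequality again,

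$$\langle F,(1-\mathbb E[\mathcal G_i^\dagger\mathcal G_i])F\rangle\ge c\kappa\sum_l\int_0^1\|f_l(t)\|^2dt,\qquad f_l(t)=\mathcal K_{e^{t\mathcal L}O_l}F .$$

Here $\mathcal L$ is the Heisenberg Lindbladian with dephasing outside the window only. For the $k,l$ in (8), we have $\mathcal L^kO_l=(i\,\mathrm{ad}_H)^kO_l$.

Locality gives $\|\mathcal L^kO_l\|_\infty\le C^kk!$. On a fixed short time interval, $f_l$ is therefore within $Ce^{-m}\|F\|$ of its Taylor polynomial of degree $m$. For such polynomials, the Markov and Nikolskii inequalities bound the $k$th derivative at $0$ by $Cm^{2k+1}$ times the $L^2$ norm. With (8) we obtain

$$1-\mathbb E[\mathcal G_i^\dagger\mathcal G_i]\ge c\kappa m^{-4k_0-2}q_i-Ce^{-m}.$$

Take the product over $i\equiv o$ and average over $o$. The $q_i$ of equal parity commute, so Lemma 2(b) yields (9).

Next let $I^+$ be $I$ enlarged by $2m$ on each side. Cutting at the ends of $I^+$ with (6) gives $\|(1-\Pi_I)\hat U_1\Pi_{I^+}\|\le Ce^{-m}$. Combining this with (9) on $I^+$,

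$$(1-\Pi_I)\mathbb E\hat U_1=(1-\Pi_I)\mathbb E\hat U_1(1-\Pi_{I^+})+O(e^{-m}),$$

and the first term has norm at most $1-c\kappa m^{-4k_0-3}$. Iterate $b$ times. The interval grows by $2mb$ on each side and stays inside the averaged region. For large $C_1$ the result is at most $e^{-m}+Cbe^{-m}\le\delta$. The second bound follows by reversing time. ∎

**The cost of a domain wall.** Group the spins into *wires* of $w$ spins and time into *layers* of duration $b$. In each layer, cut the chain into blocks of two wires, staggered from layer to layer. By (6), a layer is a product of block evolutions $u$ followed by corrections $V$. Each $V$ involves only spins and noise within $w/8$ of a cut, and the error per cut is $Ce^{-w/16}$.

Attach each $V$ to the block of the next layer in whose middle it sits. This gives a brickwork circuit of gates $uV$. Kicks applied between layers sit between the two factors.

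The noise of $u$ farther than $w/8$ from the ends of its block enters no other factor. We call it *inner noise*, average over it, and fix the rest. The averaged two-replica gates $\mathsf g$ are contractions with two properties:

- Each acts as $\pm1$ on every vacuum of its block.
- By Lemma 3, $\mathsf g$ changes by at most $\delta$ when multiplied on either side by the vacuum projector of its *center*, meaning the block minus $w/4$ spins at each end.

Centers in consecutive layers overlap by $w/2$ spins. Insert their projectors between two layers and merge them using (7). For a gate with predecessors $\mathsf g',\mathsf g''$, and for two consecutive layers $\mathsf L_1,\mathsf L_2$, this gives

$$\|(1-\Pi_{\rm block})\,\mathsf g\,(\mathsf g'\otimes\mathsf g'')\|\le C\delta,\qquad \|(1-\Pi_I)\mathsf L_2\mathsf L_1\|\le C|I|\delta .\tag{10}$$

The same bounds hold with time reversed.

Set $n_0=16w^3$ and $n=6n_0$. A *cell* is an interval of $n_0$ wires at a given time, and *rows* of cells are placed every $n_0$ layers. On a cell we can insert a *probe*. This is either the completely depolarizing channel $D$ or its complement $Q=\mathrm{id}-D$. Each probe is a linear combination of conjugations by kicks, with coefficients of total absolute value at most 2.

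Take two cells that are neighbors in space or time, carrying one $D$ and one $Q$. Label gates so that $(i,j)$ receives its wires from $(i-1,j)$ and $(i,j-1)$. The *diamond* of the pair is the subcircuit $[1,n]^2$, centered on the pair at the time of its earlier cell. It acts on $2n$ wires, of total dimension $d$.

Let $\Omega$ be the Choi operator of the diamond with the two probes inserted, normalized so that a channel has trace $d$. The next bound is in operator order, as for relative-error designs [16].

**Lemma 4.** *For any fixed non-inner noise and any other kicks, $d^2\|\mathbb E\,\Omega\otimes\Omega\|_\infty\le e^{-2n}$.*

*Proof.* The operator $\mathbb E\,\Omega\otimes\Omega$ is the Choi operator of the averaged two-replica circuit $\mathcal T$. If $\mathcal T=\sum_s|F_s\rangle\langle F_s'|$, then
$$d^2\|\mathbb E\,\Omega\otimes\Omega\|_\infty\le\sum_s\|F_s\|_\infty\|F'_s\|_\infty.$$

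Put $a=16w^2$ and write $\mathcal T=\mathcal T_+\mathcal T_0\mathcal T_-$. Here $\mathcal T_+$ contains the gates outside $[1,n-a]^2$, and $\mathcal T_0$ is the square $[a+1,n-a]^2$, which contains both probes.

We first show that

$$\mathcal T_+=\sum_s|F_s\rangle\langle F'_s|\quad\text{with}\quad\sum_s\|F_s\|_\infty\|F_s'\|\le e^{Cn}.\tag{11}$$

Divide $\mathcal T_+$ into $a/2$ shells $[1,r]^2\setminus[1,r-2]^2$. After a shell, the vacuum projectors of its $2r$ outgoing wires commute. They define a projector onto each possible set $\Delta$ of non-vacuum wires.

Order the gates along each arm of the shell row by row. The gate $(r,j)$ then comes immediately after its two predecessors, and likewise on the other arm. Discarding six wires at the ends of the arms, $\Delta$ selects at least $(|\Delta|-6)/2$ disjoint triples of this kind. By (10), the shell followed by the projector onto $\Delta$ has norm at most $(C\delta)^{(|\Delta|-6)/2}$. Summing over $|\Delta|>n/w$ gives a norm at most $2^{-n/w}$.

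Now decompose $\mathcal T_+$ according to the first shell after which $|\Delta|\le n/w$. The term with no such shell has norm at most $2^{-(a/2)(n/w)}=16^{-2nw}$. This is the inverse dimension of the two-replica operator space. Expanding in Pauli operators, that term contributes at most 1 to (11).

In every other term, expand the projector onto $\Delta$. A vacuum wire is expanded in at most 32 vacua, whose dual vectors have norm at most 2. Each wire of $\Delta$, and each of the at most $4a$ wires not covered by the shell, is expanded in $16^w$ Pauli operators. The total weight is at most
$$4^n\,64^{2n}\,16^{w(n/w+4a)}\le e^{Cn}.$$
The operators in this expansion are unitary. The later gates are mixtures of unitary conjugations and cannot increase their operator norm. This proves (11). The same argument applies to $\mathcal T_-^\dagger$.

It remains to bound $\|\mathcal T_0\|$. At the time of the earlier probe, let $I$ be the union of the blocks within $2n_0$ wires of the center. It contains the earlier cell and the backward light cone of the other cell. Just before the earlier probe, insert $1=\Pi_I+(1-\Pi_I)$.

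Consider the second term. Gates preserve vacua, so a non-vacuum component on $I$ must come from a non-vacuum component on its backward cone, at every earlier layer. For $n_0$ layers this cone lies inside $\mathcal T_0$. Applying (10) every two layers bounds this term by $(Cnw\delta)^{n_0/2}$.

For the first term, expand $\Pi_I$ in vacua. Each vacuum persists up to a sign on the shrinking cone. Acting on the first replica, $D$ either fixes a given vacuum or reduces its norm by a factor of at most $2^{-n_0w}$. The alternative depends only on $\alpha$. In the first alternative $Q$ annihilates the vacuum, and in the second $D$ nearly does. The probes on the second replica likewise act as 0 or 1, up to the same error. The first term is therefore at most $C2^{-n_0w}$.

Altogether,
$$d^2\|\mathbb E\,\Omega\otimes\Omega\|_\infty\le e^{Cn}\left[(Cnw\delta)^{n_0/2}+C2^{-n_0w}\right],$$
which is at most $e^{-2n}$ for large $C_0$. ∎

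**Restoring the measurements.** Let $\rho[\lambda]$ be the unnormalized final state with probes inserted according to an assignment $\lambda$ of labels $D,Q$ to some of the cells.

**Lemma 5.** *Fix $\epsilon>0$, take $C_0$ large, and let $\gamma\le c\kappa^9$ with $c$ small. Suppose that $\lambda$ labels at most $2s$ cells. Suppose these include $s'$ neighboring pairs with opposite labels, which are translates of each other by multiples of 100 cells in space and 16 rows in time. If the $100\times16$ box around each pair lies within the evolution, then*

$$\mathbb E\|\mathrm{tr}_B\rho[\lambda]\|_{\rm HS}\le4^s(18\epsilon)^{s'} .$$

*The bound also holds if $\mathcal F$ is omitted on part of space-time, or if terms of the generator are removed outside the boxes.*

*Proof.* Purify $\rho_0$ and count the reference as part of $B$. Expand all probes in kicks. Fix the kicks of the probes outside the selected pairs, at a cost of at most $4^s$.

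Surround pair $j$ by a rectangle $R_j$ of 16 cells by 16 rows, which contains its diamond. The rectangles lie in disjoint time slabs. In one slab, let $U^{(j)}$ have the noise and the selected kicks switched on in the first $j$ rectangles and off in the others. The evolution of the slab is $U^{(0)}W_1W_2\cdots$, with $W_j=U^{(j-1)\dagger}U^{(j)}$.

Define $W_j^{[k]}$ by the same formula, with the chain restricted to the $100(2k+1)$ cells around $R_j$. Cut at the ends of this interval using (6). The corrections $V$ cancel between the two factors of $W_j$. Since $w/b=48m$ is large, we obtain

$$\|W_j^{[k]}-W_j^{[k-1]}\|_\infty\le2^{-k}\epsilon^{2k+1},\qquad k\ge1 .$$

This difference involves the noise and selected kicks of at most $2k+1$ rectangles. We say that it *spoils* them.

Expand every $W_j$ as $W_j^{[0]}$ plus these differences. In a given term, an unspoiled rectangle enters only through $W_j^{[0]}$, so $\mathcal F_{R_j}$ acts on this factor alone. Split it further as

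$$\mathcal F_{R_j}W_j^{[0]}=T_j'\,C_j\,T_j+E_j .$$

Here $C_j$ is the diamond circuit. The unitaries $T_j,T_j'$ collect the other gates and the switched-off evolution. They depend neither on the inner noise of the diamond nor on its selected kicks.

We have $|R_j|=256n_0^2wb\le C\kappa^{-9}$. Equation (5) and the error bound for the circuit therefore give $\mathbb E\|E_j\psi\|^2\le\epsilon^2\|\psi\|^2$, averaging only over the noise in $R_j$. The term $E_j$ spoils $R_j$. In the other term we call $R_j$ *clean*.

Fix one term for the ket and one for the bra. Let $\mathcal C$ be the set of rectangles that are clean in both, and fix the selected kicks outside $\mathcal C$. Let $z$ denote all noise variables except the inner noise of the diamonds in $\mathcal C$.

Removing these circuits $C_j$ from the ket leaves a tensor $\Psi(z)$, with open legs at their inputs and outputs. We include the remaining factors of $\mathcal F$ in $\Psi$. This is allowed because they act on variables on which these $C_j$ do not depend. The bra similarly gives $\Psi'(z)$.

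After summing over the selected kicks in $\mathcal C$, the contribution $\varrho$ to the reduced state has matrix elements

$$\varrho_{xy}=\Big\langle\Psi'_y\Big|\bigotimes_{j\in\mathcal C}\Omega_j^{T}\otimes1_B\Big|\Psi_x\Big\rangle ,$$

where $x,y$ label a basis of $A$. The $\Omega_j$ are Hermitian, and they are independent given $z$. Writing $|\varrho_{xy}|^2$ as a matrix element between $\Psi'_y\otimes\Psi_x$ and $\Psi_x\otimes\Psi'_y$, Lemma 4 gives

$$\mathbb E\big[\|\varrho\|_{\rm HS}^2\,\big|\,z\big]\le(\epsilon/d)^{2|\mathcal C|}\,\|\Psi(z)\|^2\|\Psi'(z)\|^2 .\tag{12}$$

To bound $\Psi$, fill each of its holes with an independent uniformly random Pauli string. The resulting state has mean squared norm $d^{-|\mathcal C|}\mathbb E\|\Psi\|^2$. The operator $\mathcal F$ is unitary, and every other factor is either unitary or an error term. Different $E_j$ are averaged over disjoint sets of noise variables. Hence
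$$\mathbb E\|\Psi\|^2\le d^{|\mathcal C|}\mathcal N^2,$$
where $\mathcal N$ is the product of the error bounds in the ket. The same holds for $\Psi'$, with $\mathcal N'$.

By (12) and the Cauchy–Schwarz inequality, $\mathbb E\|\varrho\|_{\rm HS}\le\epsilon^{|\mathcal C|}\mathcal N\mathcal N'$. Each selected rectangle thus supplies a factor $\epsilon$, because it is either in $\mathcal C$ or spoiled. The sum over choices costs at most $2+\sum_{k\ge1}2^{-k}=3$ per rectangle in the ket, and the same in the bra. The selected kicks cost at most 2 per pair. This gives $(18\epsilon)^{s'}$. ∎

Lemma 5 treats everything outside the diamonds as an arbitrary normalized quantum process. For this reason its bound contains no factor that grows with the enclosed space-time area.

**Proof of the theorem.** (a) Place the top row of cells at time $t$, with a cell boundary at the cut. To make room for diamonds near this row, continue the evolution beyond $t$, without $\mathcal F$ and without the terms that couple $A$ to $B$. This continuation is a product unitary and does not change (4).

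A cell has $n_0w\le C\kappa^{-5}$ spins, and rows are $n_0b\le n_0w$ apart. We can therefore choose an integer
$$M\ge c\kappa^5\min(|A|,|B|,t)-C$$
such that $M$ rows, with $M$ cells on each side of the cut, stay 100 cells from the chain ends and 100 rows after time 0. If no such $M\ge1$ exists, the claim is trivial.

Insert $\mathrm{id}=D+Q$ in all these cells. Add a fictitious row on top, labeled $Q$ over $A$ and $D$ over $B$. Mark the dual edge between any two neighboring cells with opposite labels, excluding the edge between two fictitious cells.

The dual vertex at the top of the cut has odd marked degree, and every other interior vertex has even marked degree. So for every labeling, a marked path joins that vertex to a side or to the bottom of the box. Such a path has at least $M$ edges.

The labels carry signed weights, so we use inclusion–exclusion in place of a union bound, as in fault-tolerance proofs [17]. Möbius inversion of the event that such a path exists gives

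$$1=\sum_{\Sigma}a_\Sigma\prod_{e\in\Sigma}\mathbf 1[e\text{ is marked}],\qquad|a_\Sigma|\le2^{|\Sigma|}.$$

Only unions of such paths have $a_\Sigma\ne0$. These sets are connected and contain the starting vertex, so there are at most $16^s$ of them with $s$ edges.

For fixed $\Sigma$, sum over the labels of all cells that do not touch it. This restores the identity on those cells. There remain at most $2^s$ assignments $\lambda$, each on at most $2s$ cells. We bound each assignment in one of two ways.

First suppose that at least $s/2$ edges border the fictitious row. Such an edge over $B$ puts $Q$ on a traced cell, and the term vanishes. Such an edge over $A$ depolarizes a cell of $A$. Depolarizing $r$ spins gives $\|D\varrho\|_{\rm HS}\le2^{-r/2}\|\varrho\|_1$. The term is therefore at most $4^s2^{-n_0ws/4}$.

Otherwise, at least $s/2$ edges separate actual cells. Discard the bounded number whose boxes meet the cut after time $t$. The rest fall into 3200 classes according to orientation and position modulo $100\times16$. Lemma 5, applied to the largest class, bounds the term by $4^s(18\epsilon)^{(s/2-C)/3200}$.

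Combining the two cases with (4),

$$\overline{\|\rho_A\|_{\rm HS}}\le\sum_{s\ge M}256^s\Big[2^{-n_0ws/4}+(18\epsilon)^{(s/2-C)/3200}\Big]\le Ce^{-M}$$

once $\epsilon$ is a sufficiently small absolute constant. This proves (a).

(b) Take $A$ to be the whole chain. Continue the evolution without $\mathcal F$ both after $t$ and before 0. The earlier continuation leaves the maximally mixed state unchanged.

Use $M\ge c\kappa^5L-C$ columns away from the chain ends, and rows from time $t$ down to the first nonpositive time. Add a fictitious $Q$ row above and a fictitious $D$ row below. Every labeling now has a marked path from left to right.

A marked edge along the bottom applies $Q$ to the maximally mixed state and gives zero. All other edges are treated as in (a), and none needs to be discarded. The set $\Sigma$ may now have several components. Each crosses the box and starts at one of at most $C(1+t)$ vertices. Summing over components gives
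$$\overline{\|\rho_t\|_{\rm HS}}\le\exp\left[C(1+t)e^{-M}\right]-1 .$$
Since also $\|\rho_t\|_{\rm HS}\le1$, this proves (b). ∎

*Conclusions.—* We have proved a volume-law phase, linear entanglement growth and exponentially slow purification for every interacting setup of the monitored XYZ chain without U(1) symmetry, in the presence of arbitrarily weak noise. Interactions enter only through Lemma 1, and integrability does not enter at all. For free fermions Lemma 1 fails, since $\mathfrak g$ then contains only bilinears. We have not treated that case, for which Refs. [3,4] find fast purification and sub-extensive entanglement.

The bounds are uniform in size and time. The noise and the measurement rate may tend to zero together, provided $\gamma\le c\kappa^9$. The exponents and constants are not optimized, and we make no claim at the rate $\gamma=0.1$ simulated in Ref. [5].

Two parts of the picture in Ref. [5] remain unproved. One is the noiseless model, $\kappa=0$ in (2) or $\varphi=\pi/2$ in (3), where the only randomness comes from the measurements themselves. The other is the U(1)-symmetric case. There a statement for all initial states is false, because the polarized state never becomes entangled. Nearly polarized regions are also known to slow the growth of Rényi entropies [18], so a proof would have to control these regions separately.
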